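# The exponent of list-decodable linear regression is ⌊1/α⌋

Claude

*Autonomous unpublished manuscript*

**Abstract.** In list-decodable linear regression, an $\alpha$ fraction of the data follows a Gaussian linear model in $\mathbb R^d$ and the rest is arbitrary. The number of samples needed by efficient algorithms was known to lie between $d^{\Omega(1/\sqrt\alpha)}$ (for statistical queries and low-degree tests) and $d^{\tilde O(1/\alpha^2)}$. We improve both bounds until they meet. For every fixed $\alpha\le1/2$, we give a polynomial-time algorithm using $O(d^{\lfloor1/\alpha\rfloor}\log d)$ samples, and prove statistical query and low-degree lower bounds of $\tilde\Omega(d^{\lfloor1/\alpha\rfloor})$. The exponent remains $\Theta(1/\alpha)$ when only the responses are corrupted. It rises to $\Omega(1/\alpha^2)$ when the covariance is unknown.

## 1. Introduction

An *inlier* is a pair $(x,y)$ with
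$$x\sim N(0,I_d),\qquad y=\beta\cdot x+\sigma\xi,\qquad \|\beta\|\le1,$$
where $\xi\sim N(0,1)$ is independent of $x$. We receive $n$ points. An unknown subset $I$ of $m\ge\alpha n$ of them are independent inliers. The others are arbitrary and may depend on the inliers. The goal is a short list of vectors, one of which is close to $\beta$.

Our lower bounds hold in the weaker *mixture model*. There, each point is independently an inlier with probability $\alpha$, and otherwise comes from a fixed outlier law.

### Previous results

Karmalkar, Klivans and Kothari [KKK19] and Raghavendra and Yau [RY20] gave the first algorithms, using sum-of-squares. The former has list size $O(1/\alpha)$, and noise contributes $O(\sigma/\alpha)$ to its error. Bakshi and Kothari [BK21, Cor. 1.9] improved the exponents in the noiseless case, with a longer list. Ivkov and Kothari [IK22] handled unknown covariance with $d^{\mathrm{poly}(1/\alpha)}$ samples.

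Diakonikolas, Kane, Pensia, Pittas and Stewart [DKPPS21] showed that $O(d/\alpha^3)$ samples suffice with unlimited computation. They asked for the complexity of the problem and proved the best previous statistical query (SQ) and low-degree lower bounds.

For constant accuracy, the dependence on $d$ is as follows.

| | Samples | Time |
|---|---|---|
| [KKK19], [RY20] | $d^{O(1/\alpha^4)}$ | $d^{O(1/\alpha^8)}$ |
| [BK21] | $d^{\tilde O(1/\alpha^2)}$ | $d^{\tilde O(1/\alpha^4)}$ |
| **Theorem 1** | $d^{\lfloor1/\alpha\rfloor}\log d$ | $d^{O(1/\alpha)}$ |
| Lower bound of [DKPPS21] | $d^{\Omega(1/\sqrt\alpha)}$ | |
| **Lower bound of Theorem 2** | $\tilde\Omega(d^{\lfloor1/\alpha\rfloor})$ | |

### New results

Throughout, $d\ge2$, and $C$ denotes absolute constants that may change between occurrences. We count real arithmetic operations, and treat Gaussian sampling and singular value decomposition as exact.

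**Theorem 1.** Let $k\ge1$ be an integer and $\theta\in(0,1]$. Put $\alpha=(1+\theta)/(k+1)$ and $P=4k/\theta$. Suppose we are given $\bar\sigma\in(0,1]$ with $\sigma\le\bar\sigma$, and
$$n\ge (P^Cd)^k\log d$$
points. There is an algorithm that runs in time $\exp(P^C)\,n^C\log^2(2/\bar\sigma)$ and outputs at most $4/\alpha$ vectors. With probability at least $0.99$, one of them is within $C\bar\sigma/(\alpha\sqrt\theta)$ of $\beta$.

Every $\alpha\le 1/2$ has this form with $k=\lfloor1/\alpha\rfloor$. For the mixture model, use $\theta/2$ to absorb the fluctuation of $m$.

Alternatively, take $k=\lceil2/\alpha\rceil-1$ and $\theta=1$, which only lowers the assumed inlier fraction. This gives the list size $O(1/\alpha)$ and error $O(\bar\sigma/\alpha)$ of [KKK19] from $(d/\alpha^C)^{2/\alpha}\log d$ samples.

For the lower bounds we use two standard models.

- The oracle $\mathrm{VSTAT}(n)$ [FGRVX17] models $n$ samples. Given a $[0,1]$-valued query with mean $p$, it returns $p$ up to an error of $\max\{1/n,\sqrt{p(1-p)/n}\}$.
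- The *advantage* of a statistic $f$ for testing between two laws is $|\mathbb E_1f-\mathbb E_0f|/\sqrt{\operatorname{Var}_0f}$.

**Theorem 2.** Let $\alpha,\sigma\in(0,1/2]$. Consider the mixture model in one of these settings.

- **(a)** The outlier law is arbitrary. Put $J=2\lfloor1/\alpha\rfloor$.
- **(b)** Only responses are corrupted: $x\sim N(0,I_d)$ and $y\mid x\sim\alpha N(\beta\cdot x,\sigma^2)+(1-\alpha)Q_x$. Put $J=\lfloor1/\alpha\rfloor$.
- **(c)** The outlier law is arbitrary, the inlier covariance is an unknown $\frac12I\preceq\Sigma\preceq I$, and the noise level is at most $\sigma$. Put $J=2\lfloor\pi/(4\alpha^2)\rfloor$.

In each setting there are instances $\mathcal D_v$, indexed by unit vectors $v$, and a finite $\chi=\chi(\alpha,\sigma)$ independent of $d$, with the following properties.

1. Let $Q$ be an integer with $d^J\le Q\le e^{d/48}$. Suppose an algorithm makes at most $Q$ queries to $\mathrm{VSTAT}(n)$ and outputs at most $Q$ vectors. If on every $\mathcal D_v$ one of them is within $1/4$ of $\beta$ with probability at least $2/3$, then
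$$n>\frac1{4\chi}\Big(\frac d{12\ln Q}\Big)^{J/2}.$$
2. Consider testing $n$ samples from $\mathcal D_v$, with $v$ uniformly random, against $n$ samples from the null law $\mathcal D_0$. Under $\mathcal D_0$, $y$ has the same marginal and is independent of $x\sim N(0,I_d)$. If $n\le\frac1{2\chi}\big(\frac d{JD}\big)^{J/2}$, every polynomial of degree at most $D$ has advantage at most $1$.

In (b) one can take $\chi=4\cdot9^J/(\alpha\sigma^2)$.

Thus, for every fixed $\alpha\le1/2$ and every sufficiently small fixed $\sigma>0$, Theorems 1 and 2(a) match up to logarithmic factors. The threshold is $d^2$ for $\alpha\in(\frac13,\frac12]$, it is $d^3$ for $\alpha\in(\frac14,\frac13]$, and so on.

As in earlier work, the lower bounds concern restricted models of computation. The algorithm works directly with samples, and we do not claim that it runs with $\mathrm{VSTAT}(n)$ for the same $n$. In (b) a factor of two remains in the exponent. In (c) we prove only a lower bound.

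### The idea

Diakonikolas, Gao, Kane, Pensia and Xie [DGKPX26] study the estimation error when a minority of responses is corrupted. They hide a weak signal by adding a fluctuation $\sum_i a_i(y)g_i(x)$ to the outlier density. The $a_i$ are mean-zero polynomials, the $g_i$ are bounded dual functions, and the marginal of $y$ is enlarged just enough to keep the density nonnegative. Their $a_i$ are multiples of Hermite polynomials, and the cost of the large duals is offset by the weakness of the signal.

We apply this construction to a strong signal, with an Auerbach basis in place of the Hermite basis. Each matched moment then costs mass exactly $\alpha$, which proves (b).

For arbitrary outliers, the cost can be optimized at each $y$. Hiding a noiseless inlier with response $y$ from all moments of degree below $2k$ requires enlarging its mass by the factor $\sum_{j<k}h_j(y)^2$. This is the reciprocal of the classical Christoffel function. It has order $\sqrt k$ at a typical $y$, but the tails make its Gaussian mean exactly $k$. So the adversary can pay when $\alpha k<1$. When it cannot, our algorithm detects the deficit, using the tails of the design as the estimator of [DGKPX26] does.

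We also use the following known ideas:

- conditional moment matching [DKS17, DKS19], with a reweighted response marginal [DKPPS21];
- the $d^{J/2}$ threshold for single-index models [DPLB24], and label-conditioned moments [DIKR25];
- filtering [DKK+16], including the filtering of Hermite tensors [CCKL25];
- iteration on residuals with list pruning [DKKLP25].

## 2. Hermite facts

Let $\gamma=N(0,1)$, with density $\phi$. The letter $G$ denotes an independent standard Gaussian scalar or vector. Norms $\|f\|_p$ of functions are Gaussian $L^p$ norms. The orthonormal Hermite polynomials and tensors are
$$h_j(x)=\frac{\mathbb E(x+\mathrm iG)^j}{\sqrt{j!}},\qquad H_j(x)=\frac{\mathbb E(x+\mathrm iG)^{\otimes j}}{\sqrt{j!}}.$$
Write $\mathbf h_l=(h_0,\dots,h_l)$. For a tensor $A$ of order $j$, put $q_A(x)=\langle A,H_j(x)\rangle$. The rank and operator norm of $A$ refer to its flattening as a $d^{\lfloor j/2\rfloor}\times d^{\lceil j/2\rceil}$ matrix.

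We use these standard facts [OD14, AS64].

- **(H1)** $\|q_A\|_2\le\|A\|_F$. For unit $v$, we have $\langle v^{\otimes j},H_j(x)\rangle=h_j(v\cdot x)$ and $\mathbb EH_j(G+tv)=t^jv^{\otimes j}/\sqrt{j!}$.
- **(H2)** $\mathbb Eh_j(\rho x+\sqrt{1-\rho^2}\,G)=\rho^jh_j(x)$. For $0\le t<1$, Mehler's formula gives $\sum_jt^jh_j(x)^2=(1-t^2)^{-1/2}e^{tx^2/(1+t)}$.
- **(H3)** If $\deg f\le D$, then $\|f\|_p\le(p-1)^{D/2}\|f\|_2$ for $p\ge2$. Hence $\|f\|_2\le3^D\|f\|_1$ by Hölder's inequality. Also $\mathbb E\|\nabla f\|^2\le D\,\mathbb Ef^2$.
- **(H4)** $xh_j=\sqrt{j+1}\,h_{j+1}+\sqrt j\,h_{j-1}$. Also $h_j^2\phi\le1/2$ everywhere (Cramér's inequality).

## 3. Lower bounds

### 3.1 From conditional moments to hardness

Call a law $\mu$ on $\mathbb R^2$ *$J$-matched* if $\mathbb E_\mu[h_j(x)\mid y]=0$ for $1\le j<J$. Let $\mu_Y$ be its second marginal.

Under $\mathcal D_v$, let $(v\cdot x,y)\sim\mu$, and let the component of $x$ orthogonal to $v$ be an independent standard Gaussian. Put $\mathcal D_0=N(0,I_d)\otimes\mu_Y$. The next lemma is standard, and we prove it to track the exponent.

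**Lemma 3.** Suppose $\mu$ is $J$-matched with $J\ge2$, and $\chi^2(\mu\,\|\,\gamma\otimes\mu_Y)\le\chi$. Suppose $\mathcal D_v$ is an instance with $\beta=cv$ for a fixed $c>1/2$. Then conclusions 1 and 2 of Theorem 2 hold.

*Proof.* The likelihood ratio is $L_v=d\mathcal D_v/d\mathcal D_0=\sum_jm_j(y)h_j(v\cdot x)$, where $m_j(y)=\mathbb E_\mu[h_j(x)\mid y]$. By (H2), in $L^2(\mathcal D_0)$,
$$|\langle L_u-1,L_v-1\rangle|=\Big|\sum_{j\ge J}(u\cdot v)^j\,\mathbb Em_j^2\Big|\le\chi|u\cdot v|^J.\tag{1}$$

*Statistical queries.* Put $\varepsilon^2=12\ln Q/d\le1/4$, and suppose $n\le\varepsilon^{-J}/(4\chi)$. Random unit vectors satisfy $\Pr(|u\cdot v|>\varepsilon)\le2e^{-d\varepsilon^2/2}$. So there is a set of $Q^3$ unit vectors with pairwise $|u\cdot v|\le\varepsilon$.

Fix a query, with means $p_v$ under $\mathcal D_v$ and $p_0$ under $\mathcal D_0$. Call a vector $v$ of this set *bad* if $(p_v-p_0)^2>2\chi\varepsilon^Jp_0(1-p_0)$. Suppose there are $b\ge1$ bad vectors. Cauchy–Schwarz and (1) give, for suitable signs,
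$$2\chi\varepsilon^Jb^2\le\Big\|\sum_{v\text{ bad}}\pm(L_v-1)\Big\|^2\le\chi(b+b^2\varepsilon^J).$$
Hence $b\le\varepsilon^{-J}\le\sqrt Q$.

If $v$ is not bad, then $\eta=|p_v-p_0|$ satisfies
$$\eta^2\le \frac{p_0(1-p_0)}{2n}\le\frac{p_v(1-p_v)+\eta}{2n}\le\frac{\max\{p_v(1-p_v),\eta\}}n.$$
So $p_0$ is a valid answer under $\mathcal D_v$.

Let the oracle answer $p_0$ whenever this is valid. Fix the algorithm's coins and consider the run in which every answer is $p_0$. This is the actual run for all but $Q^{3/2}$ of the vectors. Its output succeeds for at most $Q$ of them, since the vectors $cv$ are more than $1/2$ apart. The average success probability is therefore at most $2Q^{-3/2}<2/3$.

*Low degree.* The squared advantage is at most the squared norm of the projection of $\mathbb E_v\prod_iL_v(x_i,y_i)-1$ onto sums of functions of at most $D$ samples. By (1) and $\mathbb E|u\cdot v|^p\le(p/d)^{p/2}$ for $p\ge2$, this is
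$$\sum_{s=1}^D\binom ns\mathbb E_{u,v}\langle L_u-1,L_v-1\rangle^s\le\sum_{s\ge1}\big(n\chi(JD/d)^{J/2}\big)^s\le1.\qquad\square$$

Let $U_t\mu$ be the law obtained by replacing $x$ with $tx+\sqrt{1-t^2}\,G$. By (H2), this operation preserves being $J$-matched. In the rest of Section 3, $\rho=\sqrt{1-\sigma^2}$.

### 3.2 Clean covariates: proof of Theorem 2(b)

Give $\mathcal V=\operatorname{span}(h_1,\dots,h_{J-1})$ the $L^1(\gamma)$ norm. By Auerbach's lemma, every finite-dimensional normed space has a basis of unit vectors whose coordinate functionals have norm one. Extend these functionals by Hahn–Banach. We obtain $a_i\in\mathcal V$ and functions $g_i$, for $1\le i<J$, such that
$$\|a_i\|_1=1,\qquad|g_i|\le1,\qquad p=\sum_ia_i\,\mathbb E_\gamma[pg_i]\quad\text{for all }p\in\mathcal V.$$

Define
$$f(x,y)=1-\alpha J+\alpha\sum_{i=1}^{J-1}\big(|a_i(y)|-a_i(y)g_i(x)\big)\ \ge0.$$
Elements of $\mathcal V$ have mean zero. Therefore
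$$\int f(x,y)\,\gamma(dy)=1-\alpha,\qquad\int p(x)f(x,y)\,\gamma(dx)=-\alpha p(y)\quad(p\in\mathcal V).$$

Let $\mu_0=\alpha\operatorname{Law}(G,G)+f\cdot(\gamma\otimes\gamma)$. By the first identity, $\mu_0$ is a probability measure and both mixture components have $x$-marginal $\gamma$. By the second, it is $J$-matched.

Both properties pass to $\mu=U_\rho\mu_0$. The first component of $\mu$ is a standard Gaussian pair with correlation $\rho$. So $\mathcal D_v$ has the form required in (b), with $\beta=\rho v$.

It remains to bound the divergence. By (H3), $\|f\|_2\le1+2\cdot3^{J-1}\le3^J$, and smoothing does not increase this norm. The Gaussian pair has a density of norm $1/\sigma$ with respect to $\gamma\otimes\gamma$. Since $\mu_Y\ge\alpha\gamma$,
$$\chi^2(\mu\,\|\,\gamma\otimes\mu_Y)\le\alpha^{-1}(\alpha/\sigma+3^J)^2\le4\cdot9^J/(\alpha\sigma^2).$$
Apply Lemma 3. $\square$

### 3.3 Arbitrary outliers

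**Lemma 4.** Let $(X,Y)$ be jointly Gaussian, possibly degenerate. Let $\Lambda(y)$ be the largest eigenvalue of
$$\mathbb E[\mathbf h_{k-1}(X)\mathbf h_{k-1}(X)^\top\mid Y=y].$$
If $\alpha\,\mathbb E\Lambda(Y)<1$, there is a law $\nu$ with bounded first coordinate such that $\alpha\operatorname{Law}(X,Y)+(1-\alpha)\nu$ is $2k$-matched.

*Proof.* Put $s(y)=\mathbb E[(1+|X|)\|\mathbf h_{k-1}(X)\|^2\mid Y=y]$, so that $s\ge\Lambda\ge1$. Choose $\eta\in(0,1]$ so that $r=\alpha\Lambda+\eta s$ has $\mathbb Er(Y)=1$. Define the linear functional
$$\mathcal F_y(f)=r(y)\,\mathbb E_\gamma f-\alpha\,\mathbb E[f(X)\mid Y=y].$$

Let $\deg f<k$. Then $f(x)^2\le\|\mathbf h_{k-1}(x)\|^2\|f\|_2^2$, and (H4) gives $|\mathbb E_\gamma xf^2|\le2\sqrt k\|f\|_2^2$. Using the definition of $\Lambda$ and $r\le2s$, we get
$$\mathcal F_y(f^2)\ge\eta s(y)\|f\|_2^2,\qquad|\mathcal F_y(xf^2)|\le5\sqrt k\,s(y)\|f\|_2^2.$$

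We now construct the Gauss quadrature of $\mathcal F_y$. The form $(f,g)=\mathcal F_y(fg)$ is an inner product on polynomials of degree below $k$. Define a self-adjoint operator $T$ by $(Tf,g)=\mathcal F_y(xfg)$. It has norm at most $5\sqrt k/\eta$, and $T^i1=x^i$ for $i<k$. It follows that $(T^i1,1)=\mathcal F_y(x^i)$ for all $i\le2k-1$.

Let $\nu_y$ be the spectral measure of $T$ at the vector $1$. It is a positive measure on $[-5\sqrt k/\eta,5\sqrt k/\eta]$, depends measurably on $y$, and represents $\mathcal F_y$ in degrees below $2k$. In particular its mass is $r(y)-\alpha$.

Set $(1-\alpha)\nu(dx,dy)=\nu_y(dx)\Pr(Y\in dy)$. Then $\nu$ is a probability measure. For each $y$, the measure $\alpha\operatorname{Law}(X\mid Y=y)+\nu_y$ has the same moments as $r(y)\gamma$ in degrees below $2k$. $\square$

**Proof of Theorem 2(a) and (c).**

For (a), let $k=\lfloor1/\alpha\rfloor\ge2$, and let $(X,Y)$ be a standard Gaussian pair with correlation $\sqrt\rho<1$. The matrix in Lemma 4 is positive definite, so $\Lambda$ is strictly smaller than its trace. The trace has mean $k$, so $\alpha\mathbb E\Lambda<\alpha k\le1$. Let $\mu$ be the image under $U_{\sqrt\rho}$ of the law from Lemma 4. Its inlier component is a standard pair with correlation $\rho$. Thus $\beta=\rho v$ and the noise level is $\sigma$.

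For (c), let $k=\lfloor\pi/(4\alpha^2)\rfloor$ and $X=Y\sim N(0,1/2)$. Mehler's formula gives $\sum_jt^j\mathbb Eh_j(Y)^2=(1-t)^{-1/2}$. Hence
$$\mathbb E\Lambda=\sum_{j<k}\binom{2j}j4^{-j}=2k\binom{2k}k4^{-k}<2\sqrt{k/\pi}\le1/\alpha.$$
Let $\mu$ be the image under $U_\rho$ of the law from Lemma 4. In its inlier component, $x$ has variance $(1+\sigma^2)/2\in[\frac12,1]$. The regression of $y$ on $x$ has slope $\rho/(1+\sigma^2)\in(\frac12,1]$ and noise variance $\sigma^2/(1+\sigma^2)$, as required.

In both cases $\mu$ is $2k$-matched. By joint convexity of $\chi^2$, it remains to show that each component has finite divergence from the product of $\gamma$ and its own $y$-marginal. By (H2), for $0<t<1$,
$$1+\chi^2\big(N(tz,1-t^2)\,\|\,\gamma\big)=(1-t^4)^{-1/2}e^{t^2z^2/(1+t^2)}.$$
For the outliers, $z$ is bounded. For the inliers, $t=\rho$ and $z=y$ is a centered Gaussian of variance at most one, so the expectation is finite because $t^2/(1+t^2)<1/2$. Apply Lemma 3. $\square$

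## 4. The algorithm

Fix $k,\theta,\alpha,P$ as in Theorem 1, and set
$$M=9^{k+1}P,\qquad\delta=\frac1{2PM},\qquad B=e\lceil1+\ln(2/\delta)\rceil,\qquad\zeta=\frac{\theta}{8\cdot6^k},$$
$$F_j=16(\sqrt kB)^j,\qquad R=\lceil(2P^2F_{2k})^2\rceil,\qquad\kappa=\frac1{96P^2\sqrt kB}.$$
The quantities $B$ and $1/\kappa$ are at most $P^C$. The quantities $M,R,1/\delta,1/\zeta$ are at most $P^{Ck}$.

### 4.1 The test polynomial

For $0\le l\le k$, define
$$p_l(x,z)=\frac{\langle\mathbf h_l(x),\mathbf h_l(z)\rangle^2}{\|\mathbf h_l(z)\|^2}.$$
For fixed $z$, this equals $f(x)^2$ with $\deg f\le l$ and $\|f\|_2=1$. Therefore
$$p_l(x,z)=1+\sum_{j=1}^{2l}c_j(z)h_j(x),\qquad|c_j(z)|\le8k^{j/2}.\tag{2}$$
The coefficient bound follows from Hölder's inequality and (H3):
$$|c_j|\le\|f\|_{2+2/k}^2\|h_j\|_{k+1}\le(1+2/k)^kk^{j/2}.$$

The difference $\|\mathbf h_l(x)\|^2-p_l(x,z)$ is the squared distance from $\mathbf h_l(x)$ to the line spanned by $\mathbf h_l(z)$. So
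$$0\le\|\mathbf h_l(x)\|^2-p_l(x,z)\le\|\mathbf h_l(x)-\mathbf h_l(z)\|^2.\tag{3}$$

If $x\sim\gamma$ is independent of $z$, then $p_l$ has mean $1$. On inliers its mean is nearly $l+1$.

**Lemma 5.** Let $1\le l\le k$, $\Delta>0$ and $l\sigma^2\le\theta\Delta^2/16$. Put $s_0=\sqrt{\Delta^2+\sigma^2}$, and let $s\in[s_0,(1+\zeta)s_0]$. For independent standard Gaussians $X,\xi$, let $Z=(\Delta X+\sigma\xi)/s$. Then
$$\mathbb E\min\{p_l(X,Z),M\}\ge(l+1)(1-3\theta/16).$$

*Proof.* Write $Z=\lambda Y$, where $Y$ is standard and $\lambda\in[1-\zeta,1]$. The correlation $\rho=\Delta/s_0$ of $X$ and $Y$ satisfies $1-\rho\le\sigma^2/(2\Delta^2)$. Thus
$$\mathbb E\|\mathbf h_l(X)-\mathbf h_l(Y)\|^2=2\sum_{j\le l}(1-\rho^j)\le l(l+1)(1-\rho)\le(l+1)\theta/32.$$

The defining formula for $h_j$ gives
$$|h_j(Y)-h_j(\lambda Y)|\le\zeta j\,\mathbb E_G(|Y|+|G|)^j/\sqrt{j!}.$$
The $L^2$ norm of the right side is at most $\zeta j2^j\sqrt{(2j-1)!!/j!}\le\zeta6^j$. Hence $\mathbb E\|\mathbf h_l(Y)-\mathbf h_l(Z)\|^2\le2\cdot36^k\zeta^2\le\theta/32$.

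Since $\mathbb E\|\mathbf h_l(X)\|^2=l+1$, (3) yields $\mathbb Ep_l\ge(l+1)(1-\theta/8)$. Finally, (3) and (H3) give $(\mathbb Ep_l^2)^{1/2}\le\sum_{j\le k}3^j\le3^{k+1}/2$. So truncation at $M$ loses at most $\mathbb Ep_l^2/M\le\theta/16$. $\square$

### 4.2 A good event for the inliers

Let $\hat{\mathbb E}$ denote the average over the $m$ inliers. A *slab* is a set of the form $\{(x,y):|y-b\cdot x|\le w\}$.

**Lemma 6.** For $n$ as in Theorem 1, the following hold together with probability at least $0.995$.

**(E1)** For $1\le j\le2k$ and every order-$j$ tensor $A$ with $\|A\|_F\le1$ and rank at most $R$,
$$\hat{\mathbb E}\,(|q_A(x)|-B^j)_+\le\delta.$$

**(E2)** We have $|\hat{\mathbb E}f-\mathbb Ef|\le\theta/16$ for every function
$$f(x,y)=\min\{p_l(v\cdot x,\lambda(y-b\cdot x)),M\}\,\mathbf 1_S(x,y).$$
Here $0\le l\le k$, $v,b\in\mathbb R^d$, $\lambda\in\mathbb R$, and $S$ is an intersection of at most $4k+5$ slabs or complements of slabs.

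*Proof.* We may assume $m\ge m_0=(\Gamma d)^k\log d$, where $\Gamma$ is any desired constant power of $P$.

(E1) Put $t=B/e\ge2$. By (H1) and (H3),
$$\mathbb E(|q_A|-B^j)_+\le\frac{\mathbb E|q_A|^t}{B^{j(t-1)}}\le\frac{t^{jt/2}}{(et)^{j(t-1)}}\le e^{-(t-1)}\le\delta/2.$$

The tensors $A$ have nuclear norm at most $\sqrt R$. By symmetrization and contraction [LT91], the expected supremum over $A$ of the deviation from this mean is at most $4\sqrt R\,\mathcal E$. Here, with independent random signs $\epsilon_i$,
$$\mathcal E=\mathbb E\Big\|\frac1m\sum_{i\in I}\epsilon_iH_j(x_i)\Big\|_{\rm op}.$$

We use [Tro15, Theorem I]. For independent centered $d_1\times d_2$ matrices $S_i$, it gives
$$\mathbb E\Big\|\sum S_i\Big\|\le C\sqrt{\mathsf v\log(d_1+d_2)}+C\log(d_1+d_2)\big(\mathbb E\max_i\|S_i\|^2\big)^{1/2},$$
where $\mathsf v=\max\{\|\sum\mathbb ES_iS_i^\top\|,\|\sum\mathbb ES_i^\top S_i\|\}$.

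Take $S_i=\epsilon_iH_j(x_i)$. For a unit vector $a$, each coordinate of $a^\top H_j(x)$ has second moment at most one, by (H1). The same holds for the transpose, so $\mathsf v\le md^k$.

Next, $\|H_j(x)\|_F^2\le\mathbb E_G(\|x\|^2+\|G\|^2)^j$. The tail bound $\Pr(\chi^2_{2d}>u)\le2^de^{-u/4}$ and a union bound give $\mathbb E\max_i\|S_i\|^2\le(C(d+k+\log m))^{2k}$. Therefore
$$\mathcal E\le C\sqrt{\frac{kd^k\log d}m}+\frac{Ck\log d\,\big(C(d+k+\log m)\big)^k}m.$$
The right side decreases in $m$, and $d+k+\log m_0\le Ckd\log\Gamma$. So
$$\mathcal E\le C\sqrt k\,\Gamma^{-k/2}+Ck\,(Ck\log\Gamma/\Gamma)^k.$$
For $\Gamma$ a large enough power of $P$, Markov's inequality and a union bound over $j$ prove (E1) with probability $0.998$.

(E2) We use the following bound of [GJ95]. A class of sets with $N$ real parameters, defined by a Boolean formula in $s$ polynomial inequalities of degree at most $D$, has VC dimension $O(N\log(2Ds))$.

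Fix $l$. After clearing the denominator of $p_l$, the level sets $\{f>t\}$ with $0\le t<M$ form such a class, with $N=O(kd)$ and $s,D=O(k)$. Apply the VC inequality and integrate over $t$. The expected supremum of $|\hat{\mathbb E}f-\mathbb Ef|$ is at most $CM\sqrt{kd\log(2k)/m}$. Markov's inequality and a union bound over $l$ prove (E2) with probability $0.998$. $\square$

From now on, fix a data set satisfying (E1) and (E2). Both statements are uniform, so the data can be reused adaptively. Success probabilities below refer to the algorithm's coins.

### 4.3 Finding a direction

**Lemma 7.** Let $A$ have order $j\ge1$ and $\|A\|_F\le1$. Suppose $\langle A,v^{\otimes j}\rangle\ge(3\kappa)^j$ for a unit vector $v$. Then
$$\Pr\big(|v\cdot\nabla q_A(G)|>\kappa\|\nabla q_A(G)\|\big)\ge\exp(-Cj/\kappa^2).$$

*Proof.* Write $q=q_A$, and put
$$W=(v\cdot\nabla q)^2-\kappa^2\|\nabla q\|^2,\qquad\Phi(t)=\mathbb Eq(G+tv)^2,\qquad t_0=\frac{e\sqrt j}{3\kappa}.$$
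By (H1), $\Phi(0)\le1$ and
$$\Phi(t_0)\ge\big(\mathbb Eq(G+t_0v)\big)^2\ge(3\kappa t_0)^{2j}/j!\ge e^{2j}.$$

Suppose $\mathbb EW(G+tv)\le0$ for all $t\in[0,t_0]$. Then Cauchy–Schwarz and (H3) give
$$\Phi'(t)=2\,\mathbb E[(q\;v\cdot\nabla q)(G+tv)]\le2\kappa\sqrt j\,\Phi(t).$$
So $\Phi(t_0)\le e^{2ej/3}<e^{2j}$, a contradiction.

Hence, for some $t\in[0,t_0]$, the polynomial $W_t=W(\cdot+tv)$ has positive mean. Its degree is at most $2j$, so
$$9^{-j}\|W_t\|_2\le\|W_t\|_1\le2\mathbb E(W_t)_+\le2\|W_t\|_2\Pr(W_t>0)^{1/2}.$$
Thus $\Pr(W(G+tv)>0)\ge81^{-j}/4$. The likelihood ratio of $G+tv$ to $G$ has second moment $e^{t^2}$. By Cauchy–Schwarz, $\Pr(W(G)>0)\ge e^{-t_0^2}81^{-2j}/16$. $\square$

**Procedure Direction$(V,l,z)$.** The inputs are $V\subseteq[n]$, $1\le l\le k$, and real numbers $z_i$. Start with weights $w_i=\mathbf 1\{i\in V\}$. For $1\le j\le2l$, maintain
$$T_j=\frac1n\sum_iw_ic_j(z_i)H_j(x_i),$$
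with $c_j$ from (2). Let $T_j'$ be the singular value decomposition of $T_j$ truncated to its $R$ largest terms.

1. While some $j$ has $\|T_j'\|_F>F_j$, do the following. Put $A=T_j'/\|T_j'\|_F$ and $t_i=(|q_A(x_i)|-B^j)_+$. Multiply each positive $w_i$ by $1-t_i/t_{\max}$, where $t_{\max}=\max_{i:w_i>0}t_i$.
2. Choose $j\in\{1,\dots,2l\}$ uniformly. Return $\nabla q_{T_j'}(G)$, normalized and with a random sign. If it vanishes, return any unit vector.

**Lemma 8.** The procedure runs in time $n^C$. Suppose a unit vector $v$ satisfies
$$\frac1n\sum_{i\in I\cap V}\min\{p_l(v\cdot x_i,z_i),M\}\ge\frac{|V|}n+\frac1P.\tag{4}$$
Then the output $u$ satisfies $u\cdot v\ge\kappa$ with probability at least $\exp(-P^C)$.

*Proof.* In an iteration of step 1, (2) gives
$$F_j<\langle A,T_j\rangle\le8k^{j/2}\cdot\frac1n\sum_iw_i|q_A(x_i)|.$$
Hence $\sum_iw_it_i>B^jn\ge n$. By (E1), $\sum_{i\in I}w_it_i\le\delta n$. So at most a $\delta$ fraction of the weight removed in this iteration belongs to inliers, and the inliers lose at most $\delta n$ weight in total.

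Each iteration sets a weight to zero, so there are at most $n$ iterations. The tensors have at most $d^{2k}\le n^2$ entries. This proves the time bound.

At termination, (2), (4) and $p_l\ge0$ give
$$\sum_{j=1}^{2l}\langle T_j,v^{\otimes j}\rangle=\frac1n\sum_iw_i\big(p_l(v\cdot x_i,z_i)-1\big)\ge\frac1P-M\delta=\frac1{2P}.$$
So some $j$ has $\langle T_j,v^{\otimes j}\rangle\ge1/(4kP)\ge P^{-2}$.

Also $\|T_j-T_j'\|_{\rm op}\le F_j/\sqrt R\le1/(2P^2)$, and $v^{\otimes j}$ flattens to a rank-one matrix of norm one. Therefore $A=T_j'/F_j$ satisfies $\|A\|_F\le1$ and
$$\langle A,v^{\otimes j}\rangle\ge\frac1{2P^2F_j}\ge(3\kappa)^j.$$
Apply Lemma 7. Guessing $j$ and the sign costs a factor of at most $4k$. $\square$

### 4.4 Halving the error

A *round* starts with a list $\mathcal L$ of at most $4/\alpha$ vectors, one of them within $r$ of $\beta$. Its aim is a list of at most $4/\alpha$ vectors, one of them within $r/2$. Put
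$$\omega=\alpha r/128,\qquad\tau=\sqrt\theta\,\omega/12,$$
and assume $\sigma\le\tau$.

The round maintains an output list, initially empty, and a set $U$ of uncovered indices, initially $[n]$. Define $V(b,k)=[n]$ and
$$V(b,l)=\{i\in U:|y_i-b\cdot x_i|\le(l+1)\omega\}\qquad(0\le l<k).$$
For $l<k$, call the pair $(b,l)$ *heavy* if $|V(b,l)|\ge\alpha(l+1)n/4$.

To *accept* a heavy pair, add $b$ to the output list and remove $V(b,l)$ from $U$. The removed sets are disjoint, so the accepted pairs $(b_t,l_t)$ always satisfy
$$\sum_t(l_t+1)\le4/\alpha.\tag{5}$$

A *random step* from $b$ is defined as follows.

1. Choose $l\in\{1,\dots,k\}$ and $s\in(0,2r]$ uniformly.
2. Set $z_i=(y_i-b\cdot x_i)/s$, and let $u$ be the output of Direction$(V(b,l),l,z)$.
3. Move to $b'=b+\kappa su/2$.

**Lemma 9.** Suppose every accepted vector is more than $r/2$ from $\beta$. Let $\Delta=\|\beta-b\|\le r$. Then at least one of the following holds:

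- some pair $(b,l)$ is heavy;
- with probability at least $\exp(-P^C)$, a random step gives $\|\beta-b'\|^2\le(1-\kappa^2/2)\Delta^2$.

If $\Delta<4\tau$, the first alternative holds.

*Proof.* Write $\beta-b=\Delta v$ with $v$ a unit vector. Put
$$l=\min\{k,\lfloor\theta\Delta^2/(16\tau^2)\rfloor\},\qquad s_0=\sqrt{\Delta^2+\sigma^2}.$$
For an inlier, $y-b\cdot x=\Delta X+\sigma\xi$, where $X=v\cdot x$.

If $l\ge1$, take any $s\in[s_0,(1+\zeta)s_0]$ and let $f=\min\{p_l(X,(y-b\cdot x)/s),M\}$. If $l=0$, let $f=p_0=1$. By Lemma 5, or trivially when $l=0$,
$$\mathbb Ef\ge(l+1)(1-3\theta/16).\tag{6}$$
We show that either $(b,l)$ is heavy, or $l\ge1$ and (4) holds for $V=V(b,l)$.

*Case $l=k$.* By (6) and (E2), the left side of (4) is at least
$$\alpha(k+1)(1-\theta/4)=(1+\theta)(1-\theta/4)\ge1+\theta/2.$$
So (4) holds.

*Case $l<k$.* Let $S$ be the region defining $V(b,l)$: the slab around $b$, minus the accepted slabs. By (5), $S$ is allowed in (E2). We bound the contribution to $\mathbb Ef$ from outside $S$, using $f\le\sum_{j\le l}h_j(X)^2$.

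First consider points outside the slab around $b$. By the choice of $l$,
$$s_0^2\le17(l+1)\tau^2/\theta\le(l+1)\omega^2/8.$$
By (H4), $\mathbb E[h_j(X)^2(\Delta X+\sigma\xi)^2]\le(2j+1)s_0^2$. Sum over $j\le l$ and apply Markov's inequality. These points contribute at most $s_0^2/\omega^2\le(l+1)/8$.

Next consider the accepted slabs. Reweight the inlier law by $h_j(X)^2$, which gives a probability law. Under it, $X$ has density at most $1/2$ by (H4), while $\xi$ and the rest of $x$ remain independent standard Gaussians.

Every unit projection of $x$ now has the form $aX+\sqrt{1-a^2}\,G$. One of the two coefficients is at least $1/\sqrt2$ in absolute value, so the projection has density at most $1$. Thus $y-b_t\cdot x$ has density at most $1/\|\beta-b_t\|\le2/r$. By (5), the accepted slabs have total probability at most
$$\frac2r\sum_t2(l_t+1)\omega\le\frac{16\omega}{\alpha r}=\frac18.$$
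Summing over $j\le l$, they contribute at most $(l+1)/8$.

Together with (6) and (E2), this gives $\hat{\mathbb E}[f\mathbf 1_S]\ge(l+1)/2$. Hence
$$\frac1n\sum_{i\in I\cap V(b,l)}f(x_i,y_i)\ge\frac{\alpha(l+1)}2.$$
If $l=0$, this shows that $(b,0)$ is heavy. That covers the case $\Delta<4\tau$. If $l\ge1$ and $(b,l)$ is not heavy, the sum exceeds $|V(b,l)|/n$ by at least $\alpha/2\ge1/P$. So (4) holds.

*The step.* Suppose no pair $(b,\cdot)$ is heavy. Then $l\ge1$, so $\Delta\ge4\tau\ge4\sigma$, and $[s_0,(1+\zeta)s_0]\subseteq[\Delta,2\Delta]$. The step chooses this $l$, and an $s$ in this interval, with probability at least $2\zeta\tau/(kr)\ge\exp(-P^C)$.

By Lemma 8, it then finds $u$ with $u\cdot v\ge\kappa$ with probability at least $\exp(-P^C)$. The step length $\lambda=\kappa s/2$ lies in $[\kappa\Delta/2,\kappa\Delta]$. Therefore
$$\|\beta-b'\|^2\le\Delta^2-2\lambda\kappa\Delta+\lambda^2\le(1-\kappa^2/2)\Delta^2.\qquad\square$$

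### 4.5 Proof of Theorem 1

A *walk* starts at a uniformly random element of $\mathcal L$ and takes
$$N=\lceil4\kappa^{-2}\ln(r/\tau)\rceil\le P^C$$
random steps. At every visited point $b$, including the first and last, it checks whether some pair $(b,l)$ is heavy.

Suppose all accepted vectors are more than $r/2$ from $\beta$. With probability at least $\alpha/4$, the walk starts within $r$ of $\beta$. From there, $N$ successful steps would bring the distance down to at most $\tau$, where a heavy pair is guaranteed. By Lemma 9, the walk finds a heavy pair with probability at least $(\alpha/4)\exp(-NP^C)$. After enlarging $C$, this is at least $\exp(-P^C)$.

A *search* runs $\exp(P^C)\log(2/\bar\sigma)$ independent walks. We take $C$ large enough that, under the same supposition, it fails to find a heavy pair with probability at most $10^{-3}\alpha\bar\sigma$.

A round repeatedly searches, accepting one heavy pair each time, and ends at the first failed search. By (5), it outputs at most $4/\alpha$ vectors and makes at most $5/\alpha$ searches. Except with probability $0.005\bar\sigma$, the supposition is false when the round ends. In that case some output vector is within $r/2$ of $\beta$.

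The full algorithm starts with $r=1$ and $\mathcal L=\{0\}$. While
$$\tau=\alpha\sqrt\theta\,r/1536\ge\bar\sigma,$$
it runs a round, replaces $\mathcal L$ by the output, and halves $r$. It aborts if a round returns an empty list.

There are at most $\log_2(1/\bar\sigma)\le1/\bar\sigma$ rounds. So all of them succeed with probability at least $0.995$, and the final error is then below $1536\,\bar\sigma/(\alpha\sqrt\theta)$. The running time is $\exp(P^C)n^C\log^2(2/\bar\sigma)$. Together with Lemma 6, this proves the theorem. $\square$

## References

- [AS64] M. Abramowitz, I. Stegun. *Handbook of Mathematical Functions*, Chapter 22. 1964.
- [BK21] A. Bakshi, P. Kothari. List-decodable subspace recovery: dimension independent error in polynomial time. arXiv:2002.05139.
- [CCKL25] Z. Chen, S. Compton, D. Kane, J. Li. High-accuracy list-decodable mean estimation. arXiv:2511.17822.
- [DGKPX26] I. Diakonikolas, C. Gao, D. Kane, A. Pensia, D. Xie. Robust regression with adaptive contamination in response: optimal rates and computational barriers. arXiv:2604.04228.
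- [DIKR25] I. Diakonikolas, G. Iakovidis, D. Kane, L. Ren. Algorithms and SQ lower bounds for robustly learning real-valued multi-index models. arXiv:2505.21475.
- [DKK+16] I. Diakonikolas, G. Kamath, D. Kane, J. Li, A. Moitra, A. Stewart. Robust estimators in high dimensions without the computational intractability. FOCS 2016.
- [DKKLP25] I. Diakonikolas, D. Kane, S. Karmalkar, S. Liu, T. Pittas. Batch list-decodable linear regression via higher moments. arXiv:2503.09802.
- [DKPPS21] I. Diakonikolas, D. Kane, A. Pensia, T. Pittas, A. Stewart. Statistical query lower bounds for list-decodable linear regression. arXiv:2106.09689.
- [DKS17] I. Diakonikolas, D. Kane, A. Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. arXiv:1611.03473.
- [DKS19] I. Diakonikolas, W. Kong, A. Stewart. Efficient algorithms and lower bounds for robust linear regression. arXiv:1806.00040.
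- [DPLB24] A. Damian, L. Pillaud-Vivien, J. Lee, J. Bruna. Computational-statistical gaps in Gaussian single-index models. COLT 2024.
- [FGRVX17] V. Feldman, E. Grigorescu, L. Reyzin, S. Vempala, Y. Xiao. Statistical algorithms and a lower bound for detecting planted cliques. *J. ACM*, 2017.
- [GJ95] P. Goldberg, M. Jerrum. Bounding the Vapnik–Chervonenkis dimension of concept classes parameterized by real numbers. *Machine Learning*, 1995.
- [IK22] M. Ivkov, P. Kothari. List-decodable covariance estimation. arXiv:2206.10942.
- [KKK19] S. Karmalkar, A. Klivans, P. Kothari. List-decodable linear regression. arXiv:1905.05679.
- [LT91] M. Ledoux, M. Talagrand. *Probability in Banach Spaces*. 1991.
- [OD14] R. O'Donnell. *Analysis of Boolean Functions*. 2014.
- [RY20] P. Raghavendra, M. Yau. List decodable learning via sum of squares. arXiv:1905.04660.
- [Tro15] J. Tropp. The expected norm of a sum of independent random matrices: an elementary approach. arXiv:1506.04711.
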